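\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{babel,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\osc}[1]{\|#1\|_{\mathrm{osc}}}
\newcommand{\tv}[1]{\|#1\|_{\mathrm{TV}}}

\begin{document}
\title{Weak Poincaré inequalities for the Ising model:\\ a meeting with Glauber, Swendsen and Wang}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a weak Poincaré inequality for the Glauber dynamics of the Ising model with plus boundary conditions, in every dimension $d\geq3$ and at every temperature below the critical one. It follows that the plus phase relaxes faster than any power of time, and that on a torus with $N$ sites the dynamics started from a random ground state mixes in $N^{1+o(1)}$ updates.
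\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the speed at which the Glauber dynamics of the Ising model on $\Z^d$ settles into a pure phase below the critical temperature. Start the dynamics from the all-plus configuration, and let $\Delta(t)$ be the amount by which the mean spin at time $t$ exceeds the spontaneous magnetization. This quantity also bounds the equilibrium autocorrelation, which Huse and Fisher \cite{HF} predicted to decay like a stretched exponential for $d=2$ and exponentially for $d\geq3$. In two dimensions, a line of work \cite{Mar,MT,LMST} has shown that $\Delta(t)$ decays faster than any power of $t$.

In higher dimensions much less has been proved. The closest work is that of Gheissari and Sinclair \cite{GS}, whose results give $\Delta(t)\leq C\exp(-c(\log t)^{1/(d-1)})$. For a torus with $N$ sites, started from all-plus or all-minus with equal probability, they obtain mixing in $N^{1+o(1)}$ updates when $d=2$, but only in $\exp(O((\log N)^{d-1}))$ updates when $d\geq3$. For $d=3$ and very low temperatures, the gap estimate of Sugimine \cite{Sug} improves these bounds but still does not make them polynomial. To our knowledge it has remained open, for any $d\geq3$, whether $\Delta(t)$ decays like a power of $t$ and whether this mixing time is polynomial in $N$. We show that for all $d\geq3$ and all $\beta>\beta_c(d)$,
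\[
\Delta(t)\leq C_\kappa t^{-\kappa}\quad\text{for every }\kappa,
\]
and that $N^{1+o(1)}$ updates suffice on the torus.

The earlier bounds use the spectral gap of a box of side $r$. This gap is governed by droplets that fill the box, although such droplets have probability of order $e^{-cr^{d-1}}$ and the accuracy sought is only $e^{-cr}$. Weak Poincaré inequalities (WPIs) \cite{RW} remove the mismatch. We follow the strategy of Andrieu, Lee, Power and Wang \cite[Sections 2.1 and 4.4]{ALPW}: prove a Poincaré inequality with a deteriorating constant on larger and larger sets, and charge the rest of the space to the oscillation of the test function. Here the sets exclude droplets of diameter more than $\ell$, and we show that the constant is only $e^{o(\ell^{d-1})}$.

Several other ideas are borrowed. Our starting point is the rapid mixing of the Swendsen--Wang algorithm \cite{GJ,Ull,FGW}. Comparisons of cluster moves with single-site moves appear for polymer models in \cite{CGG}. Sweeping a box by thin slabs goes back to \cite{Mar,Sug}, and the screening of a minus boundary by a weak field to \cite{Sch}. WPIs were combined with a sequence of warm starts in \cite{EEGP,HMRW}; the first of these also grows the domain site by site, as we do. The main new step is a local WPI for a cube. Near $\beta_c$ a droplet need not be surrounded by plus spins, so we surround it with a thin wall of weak external field, placed where it changes the measure very little.

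\subsection{A roadmap}

\begin{itemize}
\item Section~\ref{sec:fund} sets up the model and collects the known results that we use.
\item Section~\ref{sec:wpi} proves the WPI, Theorem~\ref{thm:wpi}. Subsection~\ref{sub:sw} reduces it to updates of cubes. Subsections~\ref{sub:wall} and~\ref{sub:sweep} show that a cube with a wall relaxes quickly under any boundary condition, and Subsection~\ref{sub:local} removes the wall.
\item Section~\ref{sec:app} derives the convergence results, Theorems~\ref{thm:plus} and~\ref{thm:torus}.
\item The Appendix proves two equilibrium tail bounds.
\end{itemize}

\subsection{Notation}

We fix $d\geq3$ and $\beta>\beta_c(d)$.
\begin{itemize}
\item $C$ and $c$ are positive constants that depend only on $d$ and $\beta$ and may change from line to line. Any further dependence is shown by a subscript.
\item Distances are in the supremum norm. $B_r(x)$ is the ball of radius $r$ in $\Z^d$, and $B_r:=B_r(0)$. A \emph{rectangle} is a product of $d$ intervals of $\Z$, possibly infinite. The side of a cube is its number of sites in each direction.
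\item $\partial A$ is the set of sites outside $A$ with a nearest neighbour in $A$.
\item $\sigma^A$ is the configuration $\sigma$ with the spins in $A$ reversed, and $\nabla_xf(\sigma):=f(\sigma^{\{x\}})-f(\sigma)$.
\item $\osc{f}:=\sup f-\inf f$.
\item $\nu(f)$ and $\var_\nu(f)$ are the mean and variance of $f$ under $\nu$. In $\nu(\var_Af)$, $\var_Af$ is the conditional variance under $\nu$ given the spins outside $A$.
\end{itemize}

\section{Fundamentals}\label{sec:fund}

\subsection{The model and its dynamics}

For finite $\Lambda\subset\Z^d$, a boundary condition $\tau\in\{\pm1\}^{\Z^d}$ and a field $H\geq0$, the Ising measure on configurations equal to $\tau$ outside $\Lambda$ is
\[
\mu_\Lambda^{\tau,H}(\sigma):=\frac{1}{Z_\Lambda^{\tau,H}}\exp\Big(\beta\sum_{x\sim y,\ \{x,y\}\cap\Lambda\neq\emptyset}\sigma_x\sigma_y+\sum_{x\in\Lambda}H_x\sigma_x\Big).
\]
We omit $H$ when it is zero. These measures satisfy the FKG inequality and are stochastically increasing in $\tau$ and $H$. As $\Lambda$ grows, $\mu_\Lambda^{+,H}$ decreases and $\mu_\Lambda^{-,H}$ increases \cite{FV}. We call these facts \emph{monotonicity}. They define $\mu_\Lambda^+$ for infinite $\Lambda$, and we put $\mu^+:=\mu^+_{\Z^d}$ and $m:=\mu^+(\sigma_0)$. By monotonicity, and continuity in the field in finite volume,
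\begin{equation}\label{eq:rc}
\mu_{B_r}^{+,h}(\sigma_0)\downarrow m\qquad\text{as }r\to\infty\text{ and }h\downarrow0\text{ jointly}.
\end{equation}

\begin{lem}\label{lem:excess}
Let $h_R\to0$ as $R\to\infty$. Let $A$ be a union of at most $d$ rectangles, contained in a cube of side $3R$, and let $0\leq H\leq h_R$. Then, uniformly in $A$ and $H$,
\[
\sum_{x\in A}\big(\mu_A^{+,H}(\sigma_x)-m\big)=o(R^d),
\]
and every summand is nonnegative.
\end{lem}

\begin{proof}
All but $CrR^{d-1}$ sites $x\in A$ satisfy $B_r(x)\subset A$. Take $r=\lfloor\sqrt R\rfloor$ and use monotonicity and \eqref{eq:rc}.
\end{proof}

In the \emph{Glauber dynamics} on $\Lambda$, each site of $\Lambda$ is resampled at rate one from its conditional law, and the spins outside $\Lambda$ are held at $+1$. We write $P_t^\Lambda$ for the semigroup. Using the same clocks and uniform variables for all initial states and domains gives an order-preserving coupling. For finite $\Lambda$ the Dirichlet form is $\calE(\Lambda,f):=\sum_{x\in\Lambda}\mu_\Lambda^+(\var_{\{x\}}f)$. Since the conditional probabilities are bounded below,
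\begin{equation}\label{eq:grad}
\sum_{x\in\Lambda}\mu_\Lambda^+\big((\nabla_xf)^2\big)\leq C\calE(\Lambda,f).
\end{equation}

\begin{defn}
A finite set $\Lambda$ satisfies a \emph{$\psi$-WPI} if, for all $f$ and all $s>0$,
\[
\var_{\mu_\Lambda^+}(f)\leq s\,\calE(\Lambda,f)+\psi(s)\osc{f}^2 .
\]
\end{defn}

The variance of $P^\Lambda_tf$ has derivative $-2\calE(\Lambda,P_t^\Lambda f)$, and $P_t^\Lambda$ does not increase the oscillation. As in \cite{RW}, a $\psi$-WPI and Grönwall's lemma therefore give
\begin{equation}\label{eq:decay}
\var_{\mu_\Lambda^+}(P_t^\Lambda f)\leq\big(e^{-2t/s}+\psi(s)\big)\osc{f}^2,\qquad s,t>0.
\end{equation}

\begin{defn}
A \emph{segment} is a nonempty initial portion of a finite rectangle in the lexicographic order.
\end{defn}

A segment is connected and is a union of at most $d$ rectangles.

\subsection{Clusters and equilibrium estimates}

Let $\Lambda$ be finite and $p:=1-e^{-2\beta}$. The Edwards--Sokal measure $\Pbb_\Lambda$ \cite{Gri} is a law on pairs $(\sigma,\omega)$, where $\sigma=+1$ outside $\Lambda$ and $\omega$ is a set of \emph{open} edges among those meeting $\Lambda$. A pair has weight proportional to $(p/(1-p))^{|\omega|}$ if $\sigma$ is constant across every open edge, and weight zero otherwise. The law of $\sigma$ is $\mu_\Lambda^+$. An open cluster is \emph{interior} if it is contained in $\Lambda$. Given $\omega$, the interior clusters carry independent uniform signs and all other spins are $+1$.

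\begin{prop}[\cite{GJ,Ull,FGW}]\label{prop:sw}
There is a constant $a_0$ such that for every finite $\Lambda$ and every $f$,
\[
\var_{\mu_\Lambda^+}(f)\leq C|\Lambda|^{a_0}\,\Ebb_\Lambda\big[\var(f(\sigma)\mid\omega)\big].
\]
\end{prop}

To obtain this form, contract the complement of $\Lambda$ to one vertex $\mathsf g$ and merge parallel edges. This gives a zero-field ferromagnet with couplings in $[\beta,2d\beta]$, under which $(\sigma_x\sigma_{\mathsf g})_{x\in\Lambda}$ has law $\mu_\Lambda^+$. By \cite[Theorem 1.1]{FGW}, which extends \cite{GJ} to edge-dependent couplings, its Swendsen--Wang chain has mixing time polynomial in $|\Lambda|$. The chain is reversible, so its relaxation time is polynomial too, and its Dirichlet form is the expectation on the right.

\begin{prop}[{\cite[Theorem 1.1]{DGR}}]\label{prop:dgr}
For all $x,y\in\Z^d$, $\mathrm{cov}_{\mu^+}(\sigma_x,\sigma_y)\leq Ce^{-c|x-y|}$.
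\end{prop}

The next lemma follows from Pisztora's coarse graining, and is proved in the Appendix. It is important that $c_0$ does not depend on $K$.

\begin{lem}\label{lem:tails}
There is $c_0=c_0(d,\beta)\in(0,1]$ such that the following hold for every $K\geq1$, all $\ell\geq\ell_0(K)$ and all finite $\Lambda$.
\begin{enumerate}
\item[(a)] For each $x\in\Lambda$, the $\Pbb_\Lambda$-probability that $x$ lies in an interior cluster with more than $\ell^d$ sites is at most $e^{-c_0\ell^{d-1}}$.
\item[(b)] If $A\subset\Lambda$ is contained in a cube of side $3K\ell$, then
\[
\mu_\Lambda^+\Big(\sum_{x\in A}(m-\sigma_x)>\ell^d\Big)\leq e^{-c_0\ell^{d-1}}.
\]
\end{enumerate}
\end{lem}

\section{Establishing the WPI}\label{sec:wpi}

\begin{thm}\label{thm:wpi}
There is $a=a(d)$ such that, for every $\kappa\geq1$, every segment $\Lambda$ satisfies a $\psi$-WPI with
\[
\psi(s)=C_\kappa\big(|\Lambda|^a/s\big)^\kappa .
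\]
\end{thm}

The proof uses two integer parameters $K\geq3$ and $\rho\geq1$, and the scales
\[
R:=10K^{3d}\rho,\qquad\ell:=R/K,\qquad n:=\ell^{d-1},\qquad\varepsilon_K:=K^{-1}\log K .
\]
We first fix $K$ large and then let $\rho\to\infty$. The symbol $o(\cdot)$ and the phrase ``for large $\rho$'' refer to this limit, and are uniform in all sets, boundary conditions and test functions. The constants $C$ and $c$ never depend on $K$. Throughout this section $\Lambda$ is a segment and $\mu:=\mu_\Lambda^+$.

\begin{prop}\label{prop:cubes}
There is $a_1=a_1(d)$ such that for large $\rho$,
\[
\var_\mu(f)\leq|\Lambda|^{a_1}\Big\{e^{C\varepsilon_Kn}\max_Q\mu(\var_Qf)+e^{-c_0n/2}\osc{f}^2\Big\},
\]
where $Q$ ranges over cubes of side $R$.
\end{prop}

\begin{prop}[Local WPI]\label{prop:local}
If $K$ is large enough, then for large $\rho$ and every cube $Q$ of side $R$,
\[
\mu(\var_Qf)\leq e^{C\varepsilon_Kn}\calE(\Lambda,f)+e^{-c_0n/2}\osc{f}^2 .
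\]
\end{prop}

These two propositions imply the theorem, as we now check. Their proofs occupy the rest of the section.

\begin{proof}[Proof of Theorem~\ref{thm:wpi}]
Put $\varepsilon:=c_0/(8\kappa)$. Since $\varepsilon_K\to0$, we can fix $K$ so that, for large $\rho$,
\[
\var_\mu(f)\leq|\Lambda|^{a_1}\big\{e^{\varepsilon n}\calE(\Lambda,f)+e^{-c_0n/4}\osc{f}^2\big\}.
\]
Given $s$, let $v:=s/|\Lambda|^{a_1}$. If $v$ exceeds a threshold depending on $\kappa$, take the largest $\rho$ with $e^{\varepsilon n}\leq v$. Successive values of $n$ have ratio at most $2$, so $e^{2\varepsilon n}\geq v$ and $e^{-c_0n/4}\leq v^{-\kappa}$. This gives the claim with $a=2a_1$. If $v$ is below the threshold, then $\psi(s)\geq1$ for a suitable $C_\kappa$, and the inequality is trivial.
\end{proof}

\subsection{Swendsen and Wang meet Poincaré}\label{sub:sw}

We reverse a cluster one cube at a time. The cubes are visited in a dyadic order, which keeps both the energy and the entropy of the resulting cuts small.

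Let $J\geq0$ be minimal with $2^JR\geq|\Lambda|$, and translate $\Lambda$ into $[0,2^JR)^d$. For a \emph{shift} $\xi\in\{0,\ldots,2^JR-1\}^d$, the cube $[0,2^{J+1}R)^d-\xi$ contains $\Lambda$. Subdivide it dyadically into cubes of side $2^jR$, which we call cubes of level $j$, for $j=J,\ldots,0$. List the cubes of level $0$ in depth-first order. A \emph{prefix} is the union of an initial portion of this list. It is a union of at most $2^d$ cubes of each level.

An edge inside $\Lambda$ is \emph{cut at level $j$} if its endpoints lie in different cubes of level $j$. Give the edge $e$ the weight $W_\xi(e):=d\log(2^jK)$, where $j$ is the highest level at which it is cut, and weight $0$ if it is never cut. For a uniformly random shift, $e$ is cut at level $j$ with probability $1/(2^jR)$, so its mean weight is at most $CR^{-1}\log K$. A set $G\subset\Lambda$ with $|G|\leq\ell^d$ contains at most $d\ell^d$ edges, and $\ell^d/R=n/K$. We can therefore choose a shift $\xi(G)$ with
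\begin{equation}\label{eq:weight}
\sum_{e\subset G}W_{\xi(G)}(e)\leq C_1\varepsilon_Kn ,
\end{equation}
where $C_1$ depends only on $d$.

\begin{lem}\label{lem:load}
Fix a shift $\xi$ and a prefix $\Pi$. For every $F\geq0$,
\[
\Ebb_\Lambda\Big[\sum_GF(\sigma^{G\cap\Pi})\Big]\leq|\Lambda|e^{C\varepsilon_Kn}\mu(F),
\]
where the sum is over interior clusters $G$ with $|G|\leq\ell^d$ and $\xi(G)=\xi$.
\end{lem}

\begin{proof}
Let $E_\Pi$ be the set of edges inside $\Lambda$ with exactly one endpoint in $\Pi$. Each of them leaves one of the cubes that make up $\Pi$. A cube of level $j$ has $2d(2^jR)^{d-1}$ outgoing edges, and those inside $\Lambda$ have weight at least $d\log(2^jK)$. Hence
\begin{equation}\label{eq:entropy}
\sum_{e\in E_\Pi}e^{-W_\xi(e)}\leq C\sum_{j\geq0}(2^jR)^{d-1}(2^jK)^{-d}\leq Cn/K .
\end{equation}

Given $(\sigma,\omega,G)$, let $S\subset E_\Pi$ be the set of open edges joining $G\cap\Pi$ to $G\setminus\Pi$. Put $(\sigma',\omega'):=(\sigma^{G\cap\Pi},\omega\setminus S)$. Then $\sigma'$ is constant across the edges of $\omega'$, and
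\[
\Pbb_\Lambda(\sigma,\omega)=\lambda^{|S|}\,\Pbb_\Lambda(\sigma',\omega'),\qquad\lambda:=p/(1-p).
\]
We can recover $(\sigma,\omega,G)$ from $(\sigma',\omega')$, the set $S$ and one site of $G$. So the expectation in the lemma is at most $|\Lambda|\mu(F)\sum_S\lambda^{|S|}$, where by \eqref{eq:weight} the sum runs over the sets $S\subset E_\Pi$ of total weight at most $C_1\varepsilon_Kn$. By \eqref{eq:entropy},
\[
\sum_S\lambda^{|S|}\leq e^{C_1\varepsilon_Kn}\prod_{e\in E_\Pi}\big(1+\lambda e^{-W_\xi(e)}\big)\leq e^{C\varepsilon_Kn}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cubes}]
By Proposition~\ref{prop:sw} and the Efron--Stein inequality for the signs of the interior clusters $G$,
\[
\var_\mu(f)\leq C|\Lambda|^{a_0}\,\Ebb_\Lambda\Big[\sum_G\big(f(\sigma^G)-f(\sigma)\big)^2\Big].
\]
By Lemma~\ref{lem:tails}(a), the clusters with $|G|>\ell^d$ contribute at most $|\Lambda|e^{-c_0n}\osc{f}^2$ to the expectation.

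Group the other clusters according to $\xi(G)$. For a given shift, let $Q^1,\ldots,Q^k$ be the cubes of level $0$ that meet $\Lambda$, in order, so that $k\leq|\Lambda|$. Let $\Pi_i$ be the prefix ending with $Q^i$, and let $\Pi_0:=\emptyset$. Let $g_i$ be the conditional mean of $f$ under $\mu$ given the spins outside $Q^i$, and put $F_i:=(f-g_i)^2$. The configurations $\sigma^{G\cap\Pi_{i-1}}$ and $\sigma^{G\cap\Pi_i}$ agree outside $Q^i$, so $g_i$ takes the same value at both. Telescoping and applying Cauchy--Schwarz gives
\[
\big(f(\sigma^G)-f(\sigma)\big)^2\leq2|\Lambda|\sum_{i=1}^k\big\{F_i(\sigma^{G\cap\Pi_{i-1}})+F_i(\sigma^{G\cap\Pi_i})\big\}.
\]
Apply Lemma~\ref{lem:load} to each term, and note that $\mu(F_i)=\mu(\var_{Q^i}f)$. There are at most $(2|\Lambda|R)^d$ shifts, and $R^d=e^{o(n)}$. The result follows.
\end{proof}

\subsection{Walls and the influence of the boundary}\label{sub:wall}

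Put
\[
M:=6d\beta\log K,\qquad h:=M/\rho,\qquad\eta:=1/R,
\]
with $K$ large enough that $M\geq1$. Then $\eta\leq h$, and $h\to0$ as $\rho\to\infty$.

\begin{defn}
A \emph{walled cube} is a cube $Q'$ whose side lies in $[R+20\rho,3R]$, together with the following field $H$. The \emph{depth} of a site of $Q'$ is its distance to the complement of $Q'$, and the \emph{wall} consists of the sites of depth at most $10\rho$. The field equals $h$ on the wall, $\eta$ on the rest of $Q'$, and $0$ outside $Q'$. For $z\in\Z$ we write $Q'_z:=\{x\in Q':x_d>z\}$.
\end{defn}

The set $Q'_z$ has a wall on its top and sides, but in general none on its floor. The boundary condition nevertheless has little influence on it.

\begin{prop}\label{prop:influence}
For large $\rho$, every walled cube and every $z$,
\[
\sum_{x\in Q'_z}\big(\mu_{Q'_z}^{+,H}(\sigma_x)-\mu_{Q'_z}^{-,H}(\sigma_x)\big)\leq CK^{-3d}R^d .
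\]
\end{prop}

We need two lemmas. The first shows that the wall screens a minus boundary condition.

\begin{lem}\label{lem:screen}
For large $\rho$, $\mu_{B_{4\rho}}^{-,h}(\sigma_0)\geq m-CK^{-3d}$.
\end{lem}

\begin{proof}
Let $\nu^\pm:=\mu_{B_{3\rho}}^{\pm,h}$, and let $\tau^-\leq\tau^+$ be a coupling of these two measures. Put $u(x):=\nu^+(\sigma_x)-\nu^-(\sigma_x)\geq0$ and $U_k:=\sum_{x\in B_k}u(x)$. By \eqref{eq:rc}, there is $\delta=o(1)$ with $\nu^+(\sigma_x)\leq m+\delta$ on $B_{2\rho}$.

For $\rho\leq k<2\rho$ and a constant field $s\in[0,h]$, let
\[
\Theta(s):=\Ebb\big[\log Z_{B_k}^{\tau^+,s}-\log Z_{B_k}^{\tau^-,s}\big].
\]
Each site of $\partial B_k$ has one neighbour in $B_k$, so $|\Theta(s)|\leq\beta(U_{k+1}-U_k)$.

The law of $\tau^+$ dominates $\mu^+$, so $\Ebb\mu_{B_k}^{\tau^+,s}(\sigma_x)\geq m$. Also, $\Ebb\mu_{B_k}^{\tau^-,s}(\sigma_x)\leq\Ebb\mu_{B_k}^{\tau^-,h}(\sigma_x)=\nu^-(\sigma_x)$. Therefore
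\[
\Theta'(s)\geq\sum_{x\in B_k}\big(m-\nu^-(\sigma_x)\big)\geq D_k:=U_k-\delta|B_{2\rho}| .
\]
Integrating over $[0,h]$ gives $hD_k\leq2\beta(D_{k+1}-D_k)$. Hence
\[
D_\rho\leq\Big(1+\frac h{2\beta}\Big)^{-\rho}D_{2\rho}\leq2|B_{2\rho}|\big(e^{-M/(2\beta)}+o(1)\big).
\]
Since $e^{-M/(2\beta)}=K^{-3d}$, some $x\in B_\rho$ has $u(x)\leq CK^{-3d}$. For this site $B_{3\rho}\subset B_{4\rho}(x)$, so monotonicity and translation invariance give $\mu_{B_{4\rho}}^{-,h}(\sigma_0)\geq\nu^-(\sigma_x)\geq m-u(x)$.
\end{proof}

The second lemma says that the free energy cost of a minus floor does not depend, to leading order, on the room available above it. Let $\mathbb H:=\{x:x_d\geq1\}$ and $F_L:=\{1,\ldots,L\}^{d-1}\times\{1\}$. For finite $F$, define the decreasing function $Y_F:=\exp(-2\beta\sum_{x\in F}\sigma_x)$. Set
\[
\mathsf t:=\inf_{L\geq1}\frac{-\log\mu_{\mathbb H}^+(Y_{F_L})}{L^{d-1}}\in[-2\beta,2\beta].
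\]

\begin{lem}\label{lem:floor}
\begin{enumerate}
\item[(a)] If $F_L\subset U\subset\mathbb H$, then $-\log\mu_U^+(Y_{F_L})\geq\mathsf tL^{d-1}$.
\item[(b)] Let $A=\{1,\ldots,L\}^{d-1}\times\{1,\ldots,L'\}$. As $L,L'\to\infty$ and $s\downarrow0$,
\[
-\log\mu_A^{+,s}(Y_{F_L})\leq(\mathsf t+o(1))L^{d-1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from monotonicity and the definition of $\mathsf t$.

For (b), fix $\delta>0$ and choose $L_0$ that attains the infimum up to $\delta$. Then choose $r$ and $s_0>0$ such that
\[
-\log\mu_V^{+,s_0}(Y_{F_{L_0}})\leq(\mathsf t+2\delta)L_0^{d-1},
\]
where $V$ is the set of sites of $\mathbb H$ within distance $r$ of $F_{L_0}$. Suppose that $L'>r$ and $s\leq s_0$. Apart from $C(r+L_0)L^{d-2}$ sites, $F_L$ can be tiled by translates of $F_{L_0}$ for which the corresponding translate of $V$ lies in $A$. By FKG, $-\log\mu_A^{+,s}(Y_F)$ is subadditive over disjoint sets $F$. By monotonicity each tile contributes at most $(\mathsf t+2\delta)L_0^{d-1}$, and each remaining site contributes at most $2\beta$.
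\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:influence}]
Let $Q'=\{1,\ldots,R'\}^d$. The summands lie in $[0,2]$, and they decrease when the domain grows. Any $10\rho$ layers of $Q'$ contain at most $CK^{-3d}R^d$ sites. We may therefore assume that $5\rho\leq z\leq R'-10\rho$.

Let $U:=Q'_z$, and let $A$ be the set of sites of $U$ of depth greater than $5\rho$. Then $A$ is a rectangle of height at least $5\rho$, and its bottom layer $F$ is a $(d-1)$-dimensional cube of side at least $R$. The set $\partial A$ consists of the \emph{floor} directly below $F$, which lies outside $U$, and a set $\partial'A\subset U$ of sites of depth $5\rho$.

\emph{Step 1: the boundary values on $\partial'A$.} Put $\nu^\pm:=\mu_U^{\pm,H}$ and $\nu^0:=\mu_U^+$. Couple samples $\tau^-,\tau^0,\tau^+$ of these measures so that $\tau^-\leq\tau^+$ and $\tau^0\leq\tau^+$. If $y\in\partial'A$ and $y_d>z+4\rho$, then $B_{4\rho}(y)$ lies in $U$ and in the wall. For such $y$, Lemma~\ref{lem:screen} and \eqref{eq:rc} give
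\[
\nu^-(\sigma_y)\geq m-CK^{-3d},\qquad m\leq\nu^0(\sigma_y)\leq\nu^+(\sigma_y)\leq m+o(1).
\]
There are at most $C\rho R^{d-2}$ other sites in $\partial'A$. Hence
\begin{equation}\label{eq:side}
\sum_{y\in\partial'A}\Ebb|\tau_y^0-\tau_y^-|\leq CK^{-3d}R^{d-1}.
\end{equation}

\emph{Step 2: integration in the field.} For $s\in[0,\eta]$ let
\[
\Theta(s):=\Ebb\big[\log Z_A^{\tau^0,s}-\log Z_A^{\tau^-,s}\big].
\]
We have $\Ebb\mu_A^{\tau^0,s}(\sigma_x)\geq\nu^0(\sigma_x)\geq m$. Since $H\geq\eta$ on $A$, we also have $\Ebb\mu_A^{\tau^-,s}(\sigma_x)\leq\nu^-(\sigma_x)$. Therefore
\begin{equation}\label{eq:integrate}
\eta\sum_{x\in A}\big(m-\nu^-(\sigma_x)\big)\leq\Theta(\eta)-\Theta(0).
\end{equation}

\emph{Step 3: the cost of the floor.} On the floor, $\tau^0=+1$ and $\tau^-=-1$. Reversing the floor spins of $\tau^0$ multiplies $Z_A^{\tau^0,s}$ by $\mu_A^{\tau^0,s}(Y_F)$, and the resulting boundary condition on $\partial A$ differs from $\tau^-$ only on $\partial'A$. By \eqref{eq:side},
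\[
|\Theta(s)-\tilde\Theta(s)|\leq CK^{-3d}R^{d-1},\qquad\tilde\Theta(s):=\Ebb\big[-\log\mu_A^{\tau^0,s}(Y_F)\big].
\]
Jensen's inequality and Lemma~\ref{lem:floor}(a) give
\[
\tilde\Theta(0)\geq-\log\nu^0(Y_F)\geq\mathsf t|F|.
\]
Monotonicity and Lemma~\ref{lem:floor}(b) give
\[
\tilde\Theta(\eta)\leq-\log\mu_A^{+,\eta}(Y_F)\leq(\mathsf t+o(1))|F|.
\]
Thus $\Theta(\eta)-\Theta(0)\leq CK^{-3d}R^{d-1}$ for large $\rho$.

As $\eta=1/R$, \eqref{eq:integrate} now yields $\sum_{x\in A}(m-\nu^-(\sigma_x))\leq CK^{-3d}R^d$. Lemma~\ref{lem:excess} gives $\sum_{x\in A}(\nu^+(\sigma_x)-m)=o(R^d)$, and $|U\setminus A|\leq CK^{-3d}R^d$. Adding these bounds completes the proof.
\end{proof}

\subsection{A strong Poincaré inequality for walled cubes}\label{sub:sweep}

Fix a walled cube $Q'$ with field $H$. Call a boundary condition \emph{admissible} if it equals $+1$ outside $\Lambda$. For $U\subset Q'\cap\Lambda$, let $\gamma(U)$ be the least constant such that
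\[
\var_\nu(f)\leq\gamma(U)\sum_{x\in U}\nu\big((\nabla_xf)^2\big)
\]
for all $f$ and all $\nu=\mu_U^{\tau,H}$ with $\tau$ admissible. We set $\gamma(\emptyset):=0$.

\begin{prop}\label{prop:spi}
For large $\rho$, $\gamma(Q'\cap\Lambda)\leq e^{Cn/K}$.
\end{prop}

\begin{proof}
Let $w:=R/K^d$ and $U_z:=Q'_z\cap\Lambda$. We pass from $U_z$ to $U_{z-w}$ by adding the overlapping slab
\[
T_z:=\{x\in Q'\cap\Lambda:z-w<x_d\leq z+w\}.
\]

\emph{Step 1: slabs.} We use the usual canonical paths \cite{BKMP}. Order $T_z$ lexicographically, with $x_1$ the most significant coordinate. At most $CwR^{d-2}=Cn/K$ edges join any initial portion of $T_z$ to the rest of $T_z$. Take two independent samples of $\mu_{T_z}^{\tau,H}$. Exchanging their spins on an initial portion changes their joint weight by a factor of at most $e^{Cn/K}$. Passing from one sample to the other site by site, and using Cauchy--Schwarz, gives
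\begin{equation}\label{eq:slab}
\gamma(T_z)\leq|T_z|e^{Cn/K}.
\end{equation}

\emph{Step 2: a coupling.} For admissible $\tau$, the measure $\mu_{U_z}^{\tau,H}$ is $\mu_{Q'_z}^{\tau,H}$ conditioned on plus spins in $Q'_z\setminus\Lambda$. So for $x\in U_z$,
\[
0\leq\mu_{U_z}^{+,H}(\sigma_x)-\mu_{U_z}^{\tau,H}(\sigma_x)\leq v(x):=\mu_{U_z}^{+,H}(\sigma_x)-\mu_{Q'_z}^{-,H}(\sigma_x).
\]
Since $m\leq\mu_{Q'_z}^{+,H}(\sigma_x)$, Lemma~\ref{lem:excess} and Proposition~\ref{prop:influence} give $\sum_{x\in U_z}v(x)\leq CK^{-3d}R^d$. Hence there is a height $y\in(z,z+w]$ such that the sum of $v$ over the layer $\{x\in U_z:x_d=y\}$ is at most $\mathsf d:=CK^{-2d}R^{d-1}$.

Let $\tau$ and $\tau'$ be admissible and differ only on $U_{z-w}$. Couple samples of $\mu_{U_z}^{\tau,H}$ and $\mu_{U_z}^{\tau',H}$ below a common sample of $\mu_{U_z}^{+,H}$. The expected number of disagreements on the chosen layer is then at most $\mathsf d$, so with probability at least $1/2$ there are at most $2\mathsf d$ of them. Keep only the spins on this layer. On that event, the two conditional laws of the spins above the layer have density ratio at least $e^{-8\beta\mathsf d}$. The two measures can therefore be coupled to agree above height $z+w$ with probability at least
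\[
\mathsf q:=\tfrac12e^{-8\beta\mathsf d}.
\]

\emph{Step 3: recursion.} Fix an admissible boundary condition outside $U_{z-w}=U_z\cup T_z$. Consider the reversible chain on $U_{z-w}$ that resamples $U_z$ or $T_z$, each with probability $1/2$. By Step 2, resampling $U_z$ and then $T_z$ makes any two states coalesce with probability at least $\mathsf q$. So two steps of the chain contract the oscillation by the factor $1-\mathsf q/4$, and its spectral gap is at least $\mathsf q/8$. Its Dirichlet form is the mean of $\frac12(\var_{U_z}f+\var_{T_z}f)$. Hence
\[
\gamma(U_{z-w})\leq\frac4{\mathsf q}\big(\gamma(U_z)+\gamma(T_z)\big).
\]
Starting from the empty set, we reach $Q'\cap\Lambda$ in at most $3K^d$ steps. With \eqref{eq:slab}, this gives
\[
\log\gamma(Q'\cap\Lambda)\leq CK^d\mathsf d+Cn/K+o(n).
\]
Finally, $K^d\mathsf d=CK^{-d}R^{d-1}=Cn/K$.
\end{proof}

\subsection{Removing the wall}\label{sub:local}

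Adding a wall changes the weight of a configuration by an amount that depends on the shortfall of magnetization inside the wall. A droplet of diameter $\ell$ is small compared with $R$, so among many possible walls one carries very little of this shortfall.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $I:=K^{3d}$. For $0\leq i\leq I$, let $Q_i$ be the cube of sites within distance $10\rho i$ of $Q$. Then $Q_0=Q$, and $Q_I$ has side $3R$. For $i\geq1$, $Q_i$ is a walled cube with wall $S_i:=Q_i\setminus Q_{i-1}$, and we write $H^i$ for its field. Define
\[
\mathsf D(A):=\sum_{x\in A\cap\Lambda}(m-\sigma_x),\qquad\Psi_i:=-h\mathsf D(S_i)-\eta\mathsf D(Q_{i-1}).
\]
The measure $\mu_i:=\mu_\Lambda^{+,H^i}$ has density $e^{\Psi_i}/\mu(e^{\Psi_i})$ with respect to $\mu$.

\emph{Step 1: bounding $\mu_i$ by $\mu$.} Since $\mu(\sigma_x)\geq m$, Jensen's inequality gives $\mu(e^{\Psi_i})\geq1$. For fixed $\lambda\geq1$, convexity of the log-Laplace transform, monotonicity and Lemma~\ref{lem:excess} give
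\begin{equation}\label{eq:mgf}
\log\mu(e^{\lambda\Psi_i})\leq\lambda\sum_{x\in Q_i\cap\Lambda}H_x^i\big(\mu_\Lambda^{+,\lambda H^i}(\sigma_x)-m\big)\leq\lambda h\cdot o(R^d)=o(n),
\end{equation}
because $hR$ depends only on $K$. Taking $\lambda=1+2/\varepsilon_K$, we obtain
\[
\mu_i(\Psi_i>\varepsilon_Kn)\leq e^{-(\lambda-1)\varepsilon_Kn}\mu(e^{\lambda\Psi_i})\leq e^{-2n+o(n)}.
\]
It follows that for every $x$,
\begin{equation}\label{eq:back}
\mu_i\big((\nabla_xf)^2\big)\leq e^{\varepsilon_Kn}\mu\big((\nabla_xf)^2\big)+e^{-2n+o(n)}\osc{f}^2 .
\end{equation}

\emph{Step 2: bounding $\mu$ by $\mu_i$ on a good set.} Let $\mathcal G$ be the event that $\mathsf D(A)\leq\ell^d$ for each of the sets $A=Q_0,\ldots,Q_{I-1}$ and $A=Q_I\setminus Q$. By Lemma~\ref{lem:tails}(b),
\[
\mu(\mathcal G^{c})\leq(I+1)e^{-c_0n}.
\]
Let $\iota$ be the first index $i\geq1$ that minimizes $\mathsf D(S_i)$. It is a function of the spins outside $Q$. On $\mathcal G_i:=\mathcal G\cap\{\iota=i\}$ we have $\mathsf D(S_i)\leq\ell^d/I$, and so
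\[
\Psi_i\geq-\frac{h\ell^d}I-\eta\ell^d=-\frac{(10M+1)n}K\geq-C\varepsilon_Kn .
\]
Together with \eqref{eq:mgf} for $\lambda=1$, this shows that $\mu\leq e^{C\varepsilon_Kn}\mu_i$ on $\mathcal G_i$.

\emph{Step 3: conclusion.} Let $g_i$ be the conditional mean of $f$ under $\mu_i$ given the spins outside $Q_i$. Then $g_\iota$ is a function of the spins outside $Q$, and $|f-g_\iota|\leq\osc{f}$. By Step 2,
\[
\mu(\var_Qf)\leq\mu\big((f-g_\iota)^2\big)\leq\mu(\mathcal G^c)\osc{f}^2+e^{C\varepsilon_Kn}\sum_{i=1}^I\mu_i(\var_{Q_i}f).
\]
Proposition~\ref{prop:spi}, followed by \eqref{eq:back} and \eqref{eq:grad}, gives
\[
\mu_i(\var_{Q_i}f)\leq e^{C\varepsilon_Kn}\big\{\calE(\Lambda,f)+(3R)^de^{-2n+o(n)}\osc{f}^2\big\}.
\]
We conclude by taking $K$ so large that $C\varepsilon_K\leq1/2$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Relaxation of the plus phase}

For $\Lambda\subset\Z^d$ and $x\in\Lambda$, define
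\[
\Delta_\Lambda(x,t):=(P_t^\Lambda\sigma_x)(+)-\mu_\Lambda^+(\sigma_x),
\]
where $+$ denotes the all-plus configuration. This quantity is nonnegative, and $\Delta_{\Z^d}(0,t)$ is the function $\Delta(t)$ of the Introduction.

\begin{thm}\label{thm:plus}
For every $\kappa\geq1$, every finite or infinite rectangle $\Lambda$, every $x\in\Lambda$ and every $t>0$,
\[
\Delta_\Lambda(x,t)\leq C_\kappa t^{-\kappa}.
\]
\end{thm}

The all-plus configuration is too far from equilibrium for \eqref{eq:decay} to apply directly. We therefore release the sites one at a time, which is why Theorem~\ref{thm:wpi} was stated for segments.

\begin{lem}\label{lem:anneal}
If $\Lambda$ is a rectangle with $N<\infty$ sites, then for every $\kappa\geq1$,
\[
\Delta_\Lambda(x,t)\leq C_\kappa N\big(N^{2a+1}/t\big)^{\kappa/4}.
\]
\end{lem}

\begin{proof}
Let $\Lambda_k$ be the segment formed by the first $k$ sites of $\Lambda$. Put $\pi_k:=\mu_{\Lambda_k}^+$ and $\pi_0:=\delta_+$. Start from $+$ and, for $k=1,\ldots,N$, run the dynamics on $\Lambda_k$ for time $t/N$. Sites that have not yet been released carry spin $+1$. In the order-preserving coupling, this process therefore stays above the dynamics on $\Lambda$ started from $+$.

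The measure $\pi_{k-1}$ is $\pi_k$ conditioned on the $k$th spin being $+1$, so its density $f_k$ with respect to $\pi_k$ takes values in $[0,2]$. Use reversibility, Theorem~\ref{thm:wpi}, and \eqref{eq:decay} with $s=\sqrt{t/N}$, to obtain
\[
\tv{\pi_{k-1}P_{t/N}^{\Lambda_k}-\pi_k}^2\leq\var_{\pi_k}\big(P_{t/N}^{\Lambda_k}f_k\big)\leq C_\kappa\big(N^{2a+1}/t\big)^{\kappa/2}.
\]
Markov kernels contract total variation, so the law of the process at time $t$ is within $C_\kappa N(N^{2a+1}/t)^{\kappa/4}$ of $\pi_N=\mu_\Lambda^+$.
\end{proof}

\begin{lem}\label{lem:wsm}
For every $\Lambda\subset\Z^d$ and $x\in\Lambda$, $\mu_{\Lambda\cap B_r(x)}^+(\sigma_x)-\mu_\Lambda^+(\sigma_x)\leq Ce^{-cr}$.
\end{lem}

\begin{proof}
Condition the spins of $\Lambda\cap\partial B_r(x)$ to be $+1$, one at a time. If $\nu$ is the current measure, conditioning on $\sigma_y=+1$ raises the mean of $\sigma_x$ by
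\[
\frac{\mathrm{cov}_\nu(\sigma_x,\sigma_y)}{1+\nu(\sigma_y)}\leq\mathrm{cov}_{\mu^+}(\sigma_x,\sigma_y).
\]
Here we used the GHS inequality \cite{FV}, by which covariances decrease when nonnegative fields are increased. Sum over $y$ and apply Proposition~\ref{prop:dgr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
We may assume that $t\geq2$. Let $r:=\lceil(\log t)^2\rceil$ and $\Lambda':=\Lambda\cap B_r(x)$. This is a rectangle with at most $(2r+1)^d$ sites. Started from $+$, the dynamics on $\Lambda'$ stays above the dynamics on $\Lambda$. By Lemmas~\ref{lem:anneal} and~\ref{lem:wsm},
\[
\Delta_\Lambda(x,t)\leq\Delta_{\Lambda'}(x,t)+Ce^{-cr}\leq C_\kappa t^{-\kappa/5}.
\]
Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

\begin{cor}
Let $\kappa\geq1$.
\begin{enumerate}
\item[(a)] For every finite rectangle $\Lambda$, $\tv{P_t^\Lambda(+,\cdot)-\mu_\Lambda^+}\leq C_\kappa|\Lambda|t^{-\kappa}$.
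\item[(b)] If $f$ depends only on the spins in a finite set $A$, then
\[
\var_{\mu^+}\big(P_t^{\Z^d}f\big)\leq C_\kappa|A|t^{-\kappa}\osc{f}^2 .
\]
In particular, the autocorrelation of a spin in the plus phase decays faster than any power of $t$.
\end{enumerate}
\end{cor}

\begin{proof}
Couple the dynamics started from $+$ with the stationary dynamics. They are ordered, so they differ at $(x,t)$ with probability $\Delta_\Lambda(x,t)/2$. A union bound gives (a). For (b), bound the variance by the $\mu^+$-mean of $(P_t^{\Z^d}f-P_t^{\Z^d}f(+))^2$, and use the same coupling.
\end{proof}

\begin{rem}
We do not obtain the exponential decay predicted in \cite{HF}, nor any explicit rate beyond all powers, since \eqref{eq:rc} and Lemma~\ref{lem:floor}(b) are used without a rate. We also make no claim about the mixing time from the worst initial state.
\end{rem}

\subsection{Mixing on the torus from a random ground state}

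Let $\pi$ be the zero-field Ising measure on $(\Z/L\Z)^d$, and let $P_t$ be its Glauber semigroup. Put $N:=L^d$ and $\mathsf M:=\sum_x\sigma_x$. We use two equilibrium facts from \cite{GS}, valid for all $\beta>\beta_c(d)$:
\begin{equation}\label{eq:gs}
\pi(|\mathsf M|\leq2)\leq Ce^{-cL},\qquad\pi(\sigma_x\mid\mathsf M\geq0)\geq m-Ce^{-cL}.
\end{equation}
The first is a weak form of the surface-order large deviation bound for the magnetization, which originates in \cite{Pis}. The second is the one-site case of their theorem on weak spatial mixing within a phase.

\begin{thm}\label{thm:torus}
For all $\epsilon>0$, $\kappa\geq1$ and $t\geq N^\epsilon$,
\[
\tv{\tfrac12(\delta_++\delta_-)P_t-\pi}\leq C_{\epsilon,\kappa}N^{-\kappa}.
\]
Since updates occur at total rate $N$, the dynamics mixes from a random ground state in $N^{1+o(1)}$ updates.
\end{thm}

\begin{proof}
Let $\pi^\pm$ have density $1\pm\mathrm{sgn}\,\mathsf M$ with respect to $\pi$, where $\mathrm{sgn}\,0=0$. Then $\frac12(\pi^++\pi^-)P_t=\pi$. By symmetry and the order-preserving coupling, the distance in the theorem is at most
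\begin{equation}\label{eq:torus}
\tv{\delta_+P_t-\pi^+P_t}\leq\sum_x\big\{(P_t\sigma_x)(+)-\pi^+(P_t\sigma_x)\big\}.
\end{equation}

Compare the dynamics on the torus with the dynamics on $B_{\lfloor L/4\rfloor}(x)$ with plus boundary condition. Theorem~\ref{thm:plus} and Lemma~\ref{lem:wsm} give, for every $\kappa'\geq1$,
\[
(P_t\sigma_x)(+)\leq m+Ce^{-cL}+C_{\kappa'}t^{-\kappa'}.
\]

The sign of $\mathsf M$ can change only at an update made while $|\mathsf M|\leq2$. For the stationary dynamics, the expected number of such updates by time $t$ is $Nt\,\pi(|\mathsf M|\leq2)$. Replacing the sign at time $0$ by the sign at time $t$, and using \eqref{eq:gs}, we find
\[
\pi^+(P_t\sigma_x)\geq\pi^+(\sigma_x)-CNte^{-cL}\geq m-C(1+Nt)e^{-cL}.
\]
Insert both bounds in \eqref{eq:torus}, with $t=N^\epsilon$ and $\kappa'$ large. The distance to $\pi$ is nonincreasing in $t$, so the result extends to all later times.
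\end{proof}

\appendix

\section{Deferred proofs}

We prove Lemma~\ref{lem:tails} by a Peierls argument. Let $\phi$ be the infinite-volume limit of the law of $\omega$ under $\Pbb_\Lambda$, that is, the wired random-cluster measure with parameters $(p,2)$. Write $G_x$ for the open cluster of $x$. Then $m=\phi(|G_0|=\infty)$, and $\mu^+$ is obtained by giving spin $+1$ to the infinite cluster and independent uniform signs to the finite clusters \cite{Gri}. We use two further known facts.
\begin{itemize}
\item The random-cluster measures with free boundary conditions also converge to $\phi$ \cite{Bod06,Rao}.
\item For even $b$ and $i\in\Z^d$, call $i$ \emph{good} if the restriction of $\omega$ to $B_b(bi)$ has a cluster that touches all $2d$ faces and contains every open path in $B_b(bi)$ of diameter at least $b/2$. Otherwise call $i$ \emph{bad}. Under the random-cluster measure on $B_{2b}$, the probability that $0$ is bad tends to $0$ as $b\to\infty$, uniformly over boundary conditions \cite[Theorem 3.1]{Pis}, \cite{Bod05}.
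\end{itemize}

Any finite $\Gamma\subset\Z^d$ contains at least $|\Gamma|/5^d$ indices whose boxes $B_{2b}(bi)$ are disjoint. So for any $\delta_0>0$ we can choose $b$ with
\begin{equation}\label{eq:bad}
\phi(\text{every }i\in\Gamma\text{ is bad})\leq\delta_0^{|\Gamma|}\qquad\text{for all finite }\Gamma.
\end{equation}

Two indices are \emph{$*$-adjacent} if they are at distance one. The \emph{hull} of $\Gamma$ is its union with the finite components of its complement. By the isoperimetric inequality, the hull has at most $C|\Gamma|^{d/(d-1)}$ elements. At most $C_2^k$ of the $*$-connected sets of size $k$ have a given index in their hull, where $C_2$ depends only on $d$. We fix $b$ so that \eqref{eq:bad} holds with $\delta_0=e^{-3}/C_2$. All $*$-components of bad indices are then finite almost surely. The \emph{index} of a site $x$ is the $i$ with $x\in bi+[-b/2,b/2)^d$.

\begin{lem}\label{lem:hull}
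Let $G$ be a finite cluster of diameter greater than $2b$. There is a $*$-component $\Gamma$ of bad indices whose hull contains the index of every site of $G$. In particular, $|G|\leq C|\Gamma|^{d/(d-1)}$ and $\mathrm{diam}\,G\leq b|\Gamma|$.
\end{lem}

\begin{proof}
Let $\mathcal I$ be the finite set of $i$ such that $G$ contains an open path in $B_b(bi)$ of diameter at least $b/2$. The indices of the sites of $G$ form a connected subset of $\mathcal I$. If $i\in\mathcal I$ is good, then $G$ contains the cluster that touches all faces of $B_b(bi)$. This cluster crosses each half of the box, so all nearest neighbours of $i$ belong to $\mathcal I$.

Take the hull of the component of $\mathcal I$ that contains the indices of $G$. Its inner vertex boundary consists of bad indices, by the preceding observation, and is $*$-connected by \cite[Lemma 2.1]{DP}. Let $\Gamma$ be the $*$-component of bad indices that contains this boundary.
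\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
Write $n:=\ell^{d-1}$.

(a) Let $G\subset\Lambda$ be connected. The probability that $G$ is a cluster is the probability that all edges leaving $G$ are closed, multiplied by the probability that $G$ is connected under the free random-cluster measure on $G$. The first event is decreasing, and the law of $\omega$ under $\Pbb_\Lambda$ dominates $\phi$. Hence $\Pbb_\Lambda(G_x=G)\leq\phi(G_x=G)$. By Lemma~\ref{lem:hull} and \eqref{eq:bad}, for large $\ell$,
\[
\phi(\ell^d<|G_x|<\infty)\leq\sum_{k\geq cn}e^{-3k}\leq Ce^{-cn}.
\]

(b) By monotonicity it is enough to work under $\mu^+$. Let $r\geq2b$ be a constant, depending on $K$, to be chosen below. Define
\begin{itemize}
\item $N_1$, the number of $x\in A$ with $G_x\subset B_r(x)$;
\item $\Sigma$, the sum of the spins at those sites;
\item $N_2$, the number of the remaining $x\in A$ whose cluster is finite.
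\end{itemize}
Then
\[
\sum_{x\in A}(m-\sigma_x)\leq\big(N_1-(1-m)|A|\big)-\Sigma+2N_2 .
\]
We bound the probability that each of $N_1-(1-m)|A|$, $-\Sigma$ and $N_2$ exceeds $\ell^d/4$.

Given $\omega$, $\Sigma$ is a sum of independent signs whose coefficients are at most $(2r+1)^d$ and add up to at most $(3K\ell)^d$. By Hoeffding's inequality, $-\Sigma>\ell^d/4$ has probability at most $e^{-c_K\ell^d}$.

The event $\{G_x\subset B_r(x)\}$ is local and decreasing, and its probability is at most $1-m$. The free measures converge to $\phi$. So there is $r'=r'(K)$ such that the conditional probability of this event, given any configuration outside $B_{r'}(x)$, is at most $1-m+\frac18(3K)^{-d}$. Split $A$ into $(2r'+2)^d$ classes, in each of which the boxes $B_{r'}(x)$ are disjoint. Applying Azuma's inequality in each class shows that $N_1-(1-m)|A|>\ell^d/4$ has probability at most $C_Ke^{-c_K\ell^d}$.

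Let $\mathcal C$ be the family of $*$-connected sets $\Gamma$ with $|\Gamma|\geq r/b$ whose hull contains the index of a site of $A$. By Lemma~\ref{lem:hull}, $N_2\leq C\sum_\Gamma|\Gamma|^{d/(d-1)}$, where the sum is over the bad components that belong to $\mathcal C$. One of these components has size greater than $n$ with probability at most $C(K\ell)^de^{-n}$. Let $X$ be the same sum restricted to components of size at most $n$.

If $|\Gamma|\leq n$, then $\ell^{-1}|\Gamma|^{d/(d-1)}\leq|\Gamma|$, and so
\[
\theta(\Gamma):=\exp\big(\ell^{-1}|\Gamma|^{d/(d-1)}\big)-1\leq\ell^{-1}|\Gamma|^2e^{|\Gamma|}.
\]
Write $e^{X/\ell}$ as the product of the factors $1+\theta(\Gamma)$ over the components concerned, and expand it. Distinct components are disjoint, so \eqref{eq:bad} gives
\[
\log\phi\big(e^{X/\ell}\big)\leq\sum_{\Gamma\in\mathcal C,\,|\Gamma|\leq n}\theta(\Gamma)\delta_0^{|\Gamma|}\leq\frac{C(K\ell)^d}{\ell}\sum_{k\geq r/b}k^2e^{-2k}\leq CK^de^{-r/b}n .
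\]
By Markov's inequality,
\[
\phi(N_2>\ell^d/4)\leq\exp\big(-cn+CK^de^{-r/b}n\big)+C(K\ell)^de^{-n},
\]
with $c$ and $C$ independent of $K$. Choose $r$ so that $CK^de^{-r/b}\leq c/2$. The bounds for $N_1$ and $\Sigma$ are of order $e^{-c_K\ell^d}$, and are negligible in comparison once $\ell\geq\ell_0(K)$. This proves (b), with $c_0$ independent of $K$.
\end{proof}

\end{document}
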